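\documentclass[11pt,reqno]{amsart}
\usepackage[width=150mm,height=220mm,centering]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\rmd{\,\mathrm d}
\def\supp{\operatorname{supp}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\cM{\mathcal M}
\def\cW{\mathcal W}
\def\cL{\mathcal L}
\def\cE{\mathcal E}
\def\cT{\mathcal T}

\begin{document}

\title[Local Smoothing for the Wave Equation in High Dimensions]
{Local Smoothing Estimates for the Wave Equation in High Dimensions Using Refined Decoupling and Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35L05, 42B15, 42B37.}
\keywords{Wave equation, Local smoothing, Decoupling, Two-ends Furstenberg inequality}

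\begin{abstract}
We prove Sogge's local smoothing conjecture for the wave equation on $\R^n$, $n\geq31$, in a range $p\geq 2+(2.5047\ldots)/n+O(n^{-2})$.
The previous constant was $8/3$, which cannot be lowered on general Riemannian manifolds.
The proof treats one space variable like the periodic variable of a waveguide, and uses a new two-ends Furstenberg inequality obtained from entropy.
We also show that the reverse square function conjecture for positively curved hypersurfaces in $\R^n$ implies local smoothing for the wave equation for $p\geq 2n/(n-1)+8/(n-1)^2$.
\end{abstract}

\maketitle

\section{Introduction}
A solution of the wave equation on $\R^n$ can lose $(n-1)(1/2-1/p)$ derivatives in $L^p$ at a fixed time, but it cannot stay focused for long.
Sogge \cite{So} conjectured that
\begin{equation}\label{eq:LS}
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^n\times[1,2])}\lesssim\|f\|_{L^p_s(\R^n)},
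\qquad s>(n-1)\left(\frac12-\frac1p\right)-\frac1p,
\end{equation}
for $2n/(n-1)\leq p<\infty$. The lower bound on $s$ cannot be decreased.
This conjecture implies the Bochner--Riesz, restriction and Kakeya conjectures in $\R^n$; see \cite{T99}.

Wolff \cite{W00} and {\L}aba and Wolff \cite{LW} proved \eqref{eq:LS} for large $p$.
Heo, Nazarov and Seeger \cite{HNS} reached $p>2+4/(n-3)$, and Bourgain and Demeter \cite{BD} reached $p\geq2+4/(n-1)$.
Guth, Wang and Zhang \cite{GWZ} settled the case $n=2$.
For large $n$, the best result known to us is due to Gan, He, Li and Wu \cite{GHLW}, whose range has the form
\begin{equation}\label{eq:old}
p\geq2+\frac8{3n}+O(n^{-2}).
\end{equation}
The constant $8/3$ is a barrier for every method that also applies to variable coefficients.
By the examples of Minicozzi and Sogge \cite{MS}, \eqref{eq:LS} fails on some compact manifolds if $p<2+8/(3n-3)$ and $n$ is odd, or if $p<2+8/(3n-2)$ and $n$ is even.

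Our main result shows that the Euclidean estimate holds past this barrier.
Let $\alpha=1.67513\ldots$ be the largest root of $\alpha^3-4\alpha+2=0$.

\begin{theorem}\label{thm:main}
Let $n\geq31$ and
\begin{equation*}
p_n=2+\frac{4}{n-1+(n-5)/\alpha}.
\end{equation*}
Then \eqref{eq:LS} holds for every $p_n\leq p<\infty$.
\end{theorem}

For all $n\geq31$ we have
\begin{equation*}
p_n<2+\frac8{3n-2},\qquad
p_n=2+\frac{4\alpha}{(1+\alpha)n}+O(n^{-2}),\qquad \frac{4\alpha}{1+\alpha}=2.5047\ldots.
\end{equation*}
Thus Theorem \ref{thm:main} improves the leading constant in \eqref{eq:old}. It does not prove the whole conjecture, which corresponds to the constant $2$.

For comparison, the restriction estimate of Wang and Wu \cite{WW} has the constant $28/11=2.5454\ldots$.
Other restriction estimates in high dimensions are proved in \cite{HZ,XW}, and in $\R^3$ the Bochner--Riesz conjecture has recently been announced in \cite{O}.
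Through the implications above, Theorem \ref{thm:main} gives the lower bound $1+(n-5)/\alpha$ for the dimension of Kakeya sets.
This is within a bounded amount of the Minkowski bound $1+(n-1)/\alpha$ of Katz and Tao \cite{KT}.

The cone multiplier conjecture follows in the same range.

\begin{corollary}\label{cor:cone}
Let $n\geq31$, $p_n\leq p<\infty$ and $a\in C_c^\infty((\R^n\setminus\{0\})\times\R)$.
If $\delta>n(1/2-1/p)-1/2$, then $a(\xi,\tau)(\tau-|\xi|)_+^\delta$ is a Fourier multiplier on $L^p(\R^{n+1})$.
\end{corollary}

The light cone has a vanishing principal curvature, so estimates for positively curved hypersurfaces do not apply to it directly.
Our argument nevertheless transfers them, at a cost of $O(n^{-2})$ in the exponent.

\begin{theorem}\label{thm:conditional}
Let $n\geq5$. Assume the reverse square function conjecture \eqref{eq:SF} in $\R^n$, together with its consequence, the Kakeya maximal conjecture \eqref{eq:KM}.
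Then \eqref{eq:LS} holds for
\begin{equation*}
\frac{2n}{n-1}+\frac8{(n-1)^2}\leq p<\infty.
\end{equation*}
\end{theorem}

We start from the work of Sun and Tan \cite{ST} on Schr\"odinger equations on waveguides, which adapts the combination of refined decoupling and two-ends inequalities due to Wang and Wu \cite{WW}.
We take three devices from \cite{ST}.
Some variables are passive, and wave packets that differ only in those variables are counted as separate labels on one tube.
The $L^\infty$ norm of the data is replaced by a local $L^2$ average which survives the selection of wave packets.
Finally, the pseudo-conformal map is applied to the tubes instead of the equation.
An induction on scales with a wave packet density was used for the wave equation in \cite{GHLW}; see also \cite{GWX}.

Here the passive variable is $x_n$. Forgetting it turns the planks of the wave equation into tubes in $\R^n$.
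On a time interval of length $r$, this costs a factor $r$ in the number of labels.
Our density records all thicknesses at once, so the factor is paid only at the scale where the two-ends condition holds. There it is absorbed by raising $p$ by $O(n^{-2})$.

The second ingredient is the incidence estimate in Theorem \ref{thm:twoends}.
Its algebraic core, and the number $\alpha$, come from the iteration by which Katz and Tao \cite{KT} refined Bourgain's sums-differences method \cite{B99}.
We write it in terms of entropy, as is done for arithmetic problems in \cite{GR,T25}.
What is new is that the iteration is carried out on arbitrary sparse shadings, with a dependence on their density good enough for refined decoupling.

Section \ref{sec:prelim} lists the tools, and Section \ref{sec:red} reduces our results to a mixed norm estimate.
Wave packets and their density are introduced in Section \ref{sec:packets}, and their $L^p$ estimates are proved in Section \ref{sec:dec}.
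Section \ref{sec:twoends} contains the incidence estimate, and Section \ref{sec:proof} the induction on scales.

\textbf{Notation.}
We put $m=n-1$, $p_c=2+2/m$ and $p_*=2+4/m$.
Points and frequencies in $\R^m\times\R$ are written $x=(y,z)$ and $\xi=(\xi',\sigma)$.
For $y\in\R^m$, $[y]\in\Z^m$ is its coordinatewise integer part. With $e(s)=e^{2\pi is}$, let
\begin{equation*}
U(t)f(x)=\int_{\R^n}\widehat f(\xi)e(x\cdot\xi-t|\xi|)\rmd\xi .
\end{equation*}
Implicit constants may depend on $n$, on small parameters such as $\varepsilon,\eta$, and on the parameter $D$ below, but never on a scale.
A constant $C$ in an exponent depends only on $n$ unless indicated otherwise.

\section{Preliminaries}\label{sec:prelim}

\subsection{Positively Curved Hypersurfaces}
Let $r=N^2\geq1$, let $\Phi$ be a smooth function on $\R^m$ with positive definite Hessian, and let $0\neq b\in C_c^\infty(\R^m)$.
For $T=(\xi_T,y_T)\in c_1N^{-1}\Z^m\times c_2N\Z^m$ with $|\xi_T|\lesssim1$ and $|y_T|\lesssim r$, set
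\begin{equation}\label{eq:phiT}
\phi_T(y,t)=N^{m/2}\int_{\R^m}b(N(\xi'-\xi_T))e((y-y_T)\cdot\xi'-t\Phi(\xi'))\rmd\xi'.
\end{equation}
Its tube is $\{|y-y_T-t\nabla\Phi(\xi_T)|\leq r^\eta N\}$, where $\eta>0$.
We use the refined decoupling theorem of Guth, Iosevich, Ou and Wang, found independently by Du and Zhang, in the following normalization.

\begin{proposition}[{\cite[Theorem 4.2]{GIOW}}]\label{prop:GIOW}
Let $\mathbb T$ be a set of such pairs, $|a_T|\sim1$ and $\mu\geq1$.
Let $X$ be a union of $N$-cubes in a ball of radius $O(r)$ about the origin, each meeting at most $\mu$ of the tubes. Then
\begin{equation*}
\int_X\Big|\sum_{T\in\mathbb T}a_T\phi_T\Big|^{p_*}\lesssim r^\eta\mu^{2/m}\#\mathbb T .
\end{equation*}
The constant is uniform over compact families of $\Phi,b,c_1,c_2$.
\end{proposition}

The next two statements are used only for Theorem \ref{thm:conditional}.
The reverse square function conjecture concerns a compact smooth hypersurface in $\R^n$ with positive definite second fundamental form.
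It asserts that
\begin{equation}\label{eq:SF}
\Big\|\sum_\vartheta F_\vartheta\Big\|_{p_c}\lesssim r^\varepsilon\Big\|\Big(\sum_\vartheta|F_\vartheta|^2\Big)^{1/2}\Big\|_{p_c}
\end{equation}
when the $\widehat{F_\vartheta}$ are supported in boundedly overlapping slabs of width $\sim r^{-1/2}$ and thickness $\sim r^{-1}$ along the hypersurface.
By \cite{Ca}, it implies that $\delta$-tubes of length $\sim1$ with $\delta$-separated directions satisfy
\begin{equation}\label{eq:KM}
\int_{\R^n}\Big(\sum_T1_T\Big)^{1+1/m}\lesssim\delta^{-\varepsilon}\sum_T|T|.
\end{equation}
If each $\delta$-cap contains at most $A$ directions, the triangle and H\"older inequalities give \eqref{eq:KM} with an extra factor $A^{1/m}$.

\subsection{Entropy Inequalities}
We write $H(Z|W)$ for the conditional entropy of a discrete variable, $\mathsf h(s|W)$ for the conditional differential entropy of a real variable, and $I(\cdot\,;\cdot)$ for mutual information.
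The conditioning variable $W$ is arbitrary.

\begin{lemma}\label{lem:entropy}
\begin{enumerate}
\item If $V$ takes values in $\R^m$ and $|V-F(W)|\leq\Lambda$ for a function $F$ and a random variable $\Lambda\geq1$, then $H([V]\,|W)\lesssim1+\E\log\Lambda$.
\item $\mathsf h(s|W)\leq\log2+2\,\E\log(1+|s|)$.
\item If $W'$ is a function of $(W,Z')$, then $H(Z|W)\leq H(Z|W')+H(Z'|W)$.
\item If $Y$ and $(Z,W)$ are conditionally independent given $\ell$, then $H(Z|W,Y)\geq H(Z|W)-I(\ell;Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply Gibbs' inequality to $[V]-[F(W)]$ with the weights $c(1+|k|)^{-m-1}$ on $\Z^m$.
For (2), use the density $\frac12(1+|s|)^{-2}$. Part (3) follows from the chain rule.
Part (4) follows from $I(Z;Y|W)\leq I(Z,W;Y)\leq I(\ell;Y)$.
\end{proof}

\section{Reductions}\label{sec:red}
For $D\geq2$, let $\Gamma_D=\{(\xi',\sigma):1/D\leq\sigma\leq D,\ |\xi'|_\infty\leq D\sigma\}$.

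\begin{lemma}\label{lem:reduction}
Let $p_c\leq p_0<\infty$. Suppose that
\begin{equation}\label{eq:mixed}
\int_R^{2R}\int_{\R^n}|U(t)f|^{p_0}\rmd x\rmd t\lesssim R^{m(p_0/2-1)+\varepsilon}\|f\|_2^2\|f\|_\infty^{p_0-2}
\end{equation}
for all $\varepsilon>0$, all dyadic $R\geq1$ and all $f$ with $\supp\widehat f\subset\Gamma_2$.
Then, for $p_0\leq p<\infty$ and $a\in C_c^\infty(\R^n\setminus\{0\})$,
\begin{equation}\label{eq:scaled}
\|U(t)(a^\vee*f)\|_{L^p(\R^n\times[-R,R])}\lesssim R^{m(1/2-1/p)+\varepsilon}\|f\|_p,
\end{equation}
and \eqref{eq:LS} holds.
\end{lemma}

\begin{proof}
By a partition of unity, rotations, dilations and complex conjugation, we may take $\supp a\subset\Gamma_2$ and $t\geq0$.
Summing \eqref{eq:mixed} over dyadic time intervals gives \eqref{eq:scaled} at $p=p_0$ for characteristic functions.
The classical kernel bound $\|U(t)a^\vee\|_1\lesssim(1+|t|)^{m/2}$ handles $t\leq1$ and also gives \eqref{eq:scaled} at $p=\infty$.
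Real interpolation proves \eqref{eq:scaled} for $p>p_0$.
Interpolating an exponent slightly above $p_0$ with the $L^2$ bound $O(R^{1/2})$ gives $p=p_0$.
Finally, rescale \eqref{eq:scaled} to frequency $R$, which gains a factor $R^{-1/p}$, and sum the Littlewood--Paley pieces.
\end{proof}

Corollary \ref{cor:cone} also follows from \eqref{eq:scaled}.
Up to a smooth compactly supported factor, the multiplier is a sum over dyadic $R\gtrsim1$ of the functions $R^{-\delta}a_1(\xi)\psi(R(\tau-|\xi|))$, with $a_1,\psi$ smooth and compactly supported away from the origin.
Such a function is the symbol of
\begin{equation*}
F\mapsto R^{-\delta-1}\int\psi^\vee\Big(\frac{t-s}R\Big)U(s-t)(a_1^\vee*F(\cdot,s))\rmd s .
\end{equation*}
Split $s$ and $t$ into intervals of length $R$ and use the decay of $\psi^\vee$.
By Minkowski's inequality and \eqref{eq:scaled}, the operator norm is $O(R^{-\delta+m(1/2-1/p)-1/p+\varepsilon})$, which is summable.

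\section{Wave Packet Decomposition and $L^2$ Estimates}\label{sec:packets}
Fix $D\geq2$ and an interval $I=[t_0,t_0+r]\subset[R,2R]$, where $r=N^2\geq1$ is a power of $4$.

\subsection{Wave Packet Decomposition}
Choose a real $\varphi\in C_c^\infty((-1,1)^m)$ with $\sum_{k\in\Z^m}\varphi(\cdot-k)^2=1$.
Choose $\chi\in C_c^\infty((1/(2D),2D))$ with $0\leq\chi\leq1$ and $\chi=1$ on $[1/D,D]$.
For $\theta\in N^{-1}\Z^m$ with $|\theta|_\infty\leq D+1$, put
\begin{equation*}
L_\theta\xi=(N(\xi'-\sigma\theta),\sigma),\qquad
b_\theta(\xi)=\varphi(N(\xi'/\sigma-\theta))\chi(\sigma),\qquad
e_\theta=\frac{(\theta,1)}{|(\theta,1)|}.
\end{equation*}
In the variable $L_\theta\xi$, the function $b_\theta$ is a fixed bump supported in $(-2D,2D)^n$.
For a label $P=(\theta,j)$ with $j=(j',j_n)\in(4D)^{-1}\Z^n$, define
\begin{equation*}
\widehat{\psi_P}(\xi)=(4D)^{-n/2}N^{m/2}b_\theta(\xi)e(-j\cdot L_\theta\xi),\qquad u_P(\cdot,t)=U(t-t_0)\psi_P .
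\end{equation*}
We have $\sum_\theta b_\theta^2\leq1$, with equality on $\Gamma_D$. Fourier series in $L_\theta\xi$ therefore give
\begin{equation}\label{eq:bessel}
\sum_P|\langle f,\psi_P\rangle|^2\leq\|f\|_2^2,\qquad
\Big\|\sum_Pc_P\psi_P\Big\|_2^2\leq\|c\|^2:=\sum_P|c_P|^2 .
\end{equation}
They also give $f=\sum_P\langle f,\psi_P\rangle\psi_P$ if $\supp\widehat f\subset\Gamma_D$. Note that $\supp\widehat{\psi_P}\subset\Gamma_{2D}$.

The packet $u_P$ travels along the light ray
\begin{equation*}
x_P(t)=(y_P(t),z_P(t))=L_\theta^{\mathsf T}j+(t-t_0)e_\theta .
\end{equation*}
As in \cite{Sm}, we measure the distance to the packet by
\begin{equation*}
d_P(x,t)=|w\cdot e_\theta|+\frac{|w|^2}r,\qquad w=x-x_P(t).
\end{equation*}
On $\supp b_\theta$, the function $r(|\xi|-e_\theta\cdot\xi)$ has bounded derivatives of all orders in $L_\theta\xi$.
Integration by parts in this variable shows that, for every $K$,
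\begin{equation}\label{eq:decay}
|u_P(x,t)|\lesssim_K N^{-m/2}(1+d_P(x,t))^{-K},\qquad|t-t_0|\leq4r.
\end{equation}

\subsection{The Density of a Sequence}
Set $\omega_P=y_P(0)/R\in\R^m$. For $(x,t)\in\R^n\times I$, $1\leq\rho\leq r$ and $\omega\in\R^m$, consider the test family
\begin{equation*}
\cT(x,t,\rho,\omega)=\{P:d_P(x,t)\leq\rho,\ |\omega_P-\omega|\leq1/N\}.
\end{equation*}
It has $O(r^C)$ elements. Define
\begin{equation*}
\cM(c)=\sup_{x,t,\rho,\omega}\frac{N^m}\rho\sum_{P\in\cT(x,t,\rho,\omega)}|c_P|^2 .
\end{equation*}
Deleting coefficients does not increase $\cM(c)$, and $\sup_P|c_P|^2\leq\cM(c)$.

\begin{lemma}\label{lem:initial}
Let $R/2\leq r\leq R$ and $c_P=\langle U(t_0)f,\psi_P\rangle$. Then $\cM(c)\lesssim R^{m+\varepsilon}\|f\|_\infty^2$ for every $\varepsilon>0$.
\end{lemma}

\begin{proof}
We may assume that $R$ is large. Fix $\cT=\cT(x,t,\rho,\omega)$ and a small $\eta>0$.
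Let $E$ be the union of the sets $\{\tilde x:d_P(\tilde x,0)\leq R^\eta\}$ over $P\in\cT$.
Since $c_P=\langle f,u_P(\cdot,0)\rangle$, \eqref{eq:bessel} and \eqref{eq:decay} give
\begin{equation*}
\sum_{P\in\cT}|c_P|^2\lesssim\|f1_E\|_2^2+\|f\|_\infty^2\leq(|E|+1)\|f\|_\infty^2 .
\end{equation*}
Let $\tilde x=(\tilde y,\tilde z)\in E$ belong to the set of $P$. Then $|\tilde y-R\omega|\lesssim R^\eta N$.
With $w=x-x_P(t)$ and $\tilde w=\tilde x-x_P(0)$, we have $x-\tilde x=te_\theta+w-\tilde w$. Hence
\begin{equation*}
|y-\tilde y|^2+(z-\tilde z)^2-t^2=|w-\tilde w|^2+2t(w-\tilde w)\cdot e_\theta=O(R^{1+\eta}\rho).
\end{equation*}
If $\rho/R$ is smaller than a suitable constant, then $z-\tilde z\gtrsim R$.
For fixed $\tilde y$, the last identity then confines $\tilde z$ to an interval of length $O(R^\eta\rho)$.
Otherwise the same conclusion follows from $|z-\tilde z|\lesssim R\lesssim\rho$.
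Thus $|E|\lesssim R^{n\eta}N^m\rho$, which proves the lemma.
\end{proof}

The density is essentially unchanged when we pass to a shorter interval.

\begin{lemma}\label{lem:descent}
Let $0<\eta<1/2$, let $r$ be large, and let $I'=[t_1,t_1+r']\subset I$, where $r'=N'^2\leq r^{1-\eta}$ is a power of $4$.
Every finite sum $u=\sum c_Pu_P$ has an expansion $u=\sum c'_{P'}u_{P'}$ in the packets associated with $I'$ and $2D$, such that
\begin{equation*}
\|c'\|\leq\|c\|,\qquad\cM(c')\lesssim r^{n\eta}\cM(c).
\end{equation*}
\end{lemma}

\begin{proof}
Take $c'_{P'}=\langle u(\cdot,t_1),\psi_{P'}\rangle$. The first bound is \eqref{eq:bessel}.

The inner product $\langle u_P(\cdot,t_1),\psi_{P'}\rangle$ vanishes unless $|\theta-\theta'|\lesssim1/N'$.
In that case the window $b_{\theta'}$ of $P'$ has bounded derivatives in $L_\theta\xi$.
As in \eqref{eq:decay}, the inner product is then $O_K((1+d_P(x_{P'}(t_1),t_1))^{-K})$.
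Call $P$ and $P'$ related if $|\theta-\theta'|\lesssim1/N'$ and $d_P(x_{P'}(t_1),t_1)\leq r^\eta$.
The unrelated $P$ contribute $O_K(r^{-K}\cM(c)^{1/2})$ to each $c'_{P'}$.

Fix a test family $\cT'=\cT(x,t,\rho,\omega)$ at scale $r'$, and let $\cW$ consist of the $P$ related to some $P'\in\cT'$. By \eqref{eq:bessel},
\begin{equation}\label{eq:descent}
\sum_{P'\in\cT'}|c'_{P'}|^2\lesssim\sum_{P\in\cW}|c_P|^2+r^{-m}\cM(c).
\end{equation}
For such a pair, write $w_0=x_{P'}(t_1)-x_P(t_1)$ and $w_1=x-x_{P'}(t)$, so that
\begin{equation*}
x-x_P(t)=w_0+w_1+(t-t_1)(e_{\theta'}-e_\theta).
\end{equation*}
We have $|w_1|^2\leq\rho r'$ and $|w_1\cdot e_\theta|\lesssim|w_1\cdot e_{\theta'}|+|w_1|/N'\lesssim\rho$.
The last vector has length $O(N')$, and its component along $e_\theta$ is $O(r'|e_{\theta'}-e_\theta|^2)=O(1)$.
It follows that
\begin{equation*}
d_P(x,t)\lesssim\rho+r^\eta,\qquad
|\omega_P-\omega_{P'}|\leq\frac{|w_0|}R+2|e_\theta-e_{\theta'}|\lesssim\frac{r^\eta}{N'} .
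\end{equation*}
So $\cW$ is covered by $O((r^\eta N/N')^m)$ test families at scale $r$ with thickness $O(\rho+r^\eta)\leq r$.
The right side of \eqref{eq:descent} is therefore $O(r^{n\eta}\rho N'^{-m}\cM(c))$.
\end{proof}

\subsection{Projected Tubes}\label{sec:projected}
Fix a small $\eta>0$. A \emph{cell} is a cube of the grid of side $N$ in $\R^m\times I$.
When a function of $(y,z,t)$ is integrated over a set of cells, $z$ ranges over $\R$. Put
\begin{equation*}
\Pi_P=\{(y,t):|y-y_P(t)|\leq r^\eta N,\ t_0-r/2\leq t\leq t_0+3r/2\},
\end{equation*}
and write $P\sim B$ if the cell $B$ meets $\Pi_P$.
Many labels have the same tube, and we count all of them.

Call $u=\sum_{P\in\cW}c_Pu_P$ a \emph{normalized sum} if $\cM(c)\leq1$, the points $x_P(t_0)$ lie in a cube of diameter $r/2$, and $c_0\leq|c_P|<2c_0$ for some $c_0>0$.
Such a sum has $O(r^C)$ terms, and every subsum is normalized.
An error is \emph{negligible} if the norm in question is $O_K(r^{-K}c_0)$ for all $K$.
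By \eqref{eq:decay}, we may replace $u$ on each cell $B$ by the sum over $P\sim B$ with a negligible total error.
In particular, only the cells in a ball of radius $O(r)$ need to be considered.

Following \cite{ST}, we apply the projective map
\begin{equation}\label{eq:proj}
(y,t)\mapsto\Big(-\frac{Ry}{Nt},\,s\Big),\qquad s=\frac{R^2}r\Big(\frac1{t_0}-\frac1t\Big).
\end{equation}
It sends $I$ into $[0,1]$. For $t\sim R$ it has $\mathrm ds/\mathrm dt\sim1/r$ and contracts each horizontal slice by a factor $\sim N$.
The axis of $\Pi_P$ becomes the graph of an affine map $\ell_P(s)$ with slope $N\omega_P$.
For a normalized sum these slopes lie in a ball of radius $3N$.
Testing $\cM(c)\leq1$ with $\rho=r$ at the center of the cube shows that every unit ball contains at most
\begin{equation}\label{eq:A}
A=N^{2-m}c_0^{-2}
\end{equation}
of the slopes.

\section{Refined Decoupling}\label{sec:dec}
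Let $u$ be a normalized sum, and let $\tilde u_\sigma(y,t)$ be its Fourier transform in $z$.
Since $\sigma$ stays in a bounded interval, Bernstein's inequality gives
\begin{equation}\label{eq:bernstein}
\int_\R|u(y,z,t)|^p\rmd z\lesssim\Big(\int|\tilde u_\sigma(y,t)|^2\rmd\sigma\Big)^{p/2},\qquad p\geq2.
\end{equation}
Group the labels according to $T=(\theta,j')$. Then
\begin{equation*}
\tilde u_\sigma(y,t)=\sum_Ta_T(\sigma)\phi_{T,\sigma}(y,t-t_0),\qquad
|a_T(\sigma)|=(4D)^{-n/2}\chi(\sigma)\Big|\sum_{P\in T}c_Pe(-j_n\sigma)\Big|.
\end{equation*}
Here $\phi_{T,\sigma}$ is \eqref{eq:phiT} with $\Phi(\xi')=(|\xi'|^2+\sigma^2)^{1/2}$, $b=\varphi(\cdot/\sigma)$, $\xi_T=\sigma\theta$ and $y_T=Nj'$.
Its axis is $y=y_P(t)$ for any $P\in T$, and does not depend on $\sigma$.
Each group has $O(r)$ labels, so Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:aT}
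\int|a_T(\sigma)|^2\rmd\sigma\lesssim\sum_{P\in T}|c_P|^2,\qquad
\sup_\sigma|a_T(\sigma)|^2\lesssim r\sum_{P\in T}|c_P|^2 .
\end{equation}
All integrals in $\sigma$ are over $[1/(2D),2D]$. The next proof is modeled on the case $j=0$ of \cite[Theorem 5.1]{ST}.

\begin{lemma}\label{lem:dec}
Let $X$ be a set of cells, and suppose that $\#\{P\in\cW:P\sim B\}\leq\mu$ for all $B\in X$, where $\mu\geq1$. Then
\begin{equation*}
\int_X|u|^{p_*}\lesssim r^{2\eta}(\mu c_0^2)^{2/m}\|c\|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Put $g_\sigma(B)=c_0^2+\sum_{T\sim B}|a_T(\sigma)|^2$. By \eqref{eq:aT}, $\int g_\sigma(B)\rmd\sigma\lesssim\mu c_0^2$ for $B\in X$.

Fix $\sigma$. Sort the coefficients into dyadic classes $|a_T(\sigma)|\sim a$, and the cells into dyadic classes $g_\sigma(B)\sim G$.
After the coefficients below $r^{-K}c_0$ are removed, with $K$ large, there are $O(\log r)$ classes of each kind.
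A cell of class $G$ meets $O(G/a^2)$ tubes of class $a$.
If it meets none, their contribution to it is negligible. On the other cells we apply Proposition \ref{prop:GIOW}. Summing over the classes,
\begin{equation*}
\sum_{B\in X}g_\sigma(B)^{-2/m}\int_B|\tilde u_\sigma|^{p_*}\lesssim r^{2\eta}\Big(c_0^2+\sum_T|a_T(\sigma)|^2\Big).
\end{equation*}
Since $p_*/2=1+2/m$, H\"older's inequality gives, on $B$,
\begin{equation*}
\Big(\int|\tilde u_\sigma|^2\rmd\sigma\Big)^{p_*/2}\leq\Big(\int g_\sigma(B)\rmd\sigma\Big)^{2/m}\int g_\sigma(B)^{-2/m}|\tilde u_\sigma|^{p_*}\rmd\sigma .
\end{equation*}
Integrate over $X$ and use \eqref{eq:bernstein} and \eqref{eq:aT}.
\end{proof}

For Theorem \ref{thm:conditional} we also need a bound, with a loss, at the conjectured exponent.

\begin{lemma}\label{lem:critical}
Assume \eqref{eq:SF} and \eqref{eq:KM}. Then every normalized sum satisfies
\begin{equation*}
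\int_{\R^n\times I}|u|^{p_c}\lesssim r^{2/m+C\eta}\|c\|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
Write $\Pi_T$ for the common tube of the labels in $T$, and set
\begin{equation*}
g_\sigma=N^{-m}\sum_T|a_T(\sigma)|^21_{\Pi_T},\qquad g=N^{-m}c_0^2\sum_{P\in\cW}1_{\Pi_P}.
\end{equation*}
Cover $I$ by $O(r^\eta)$ intervals of length $r^{1-\eta}$.
For each of them, multiply $\tilde u_\sigma$ by an adapted Schwartz function of $t$ with Fourier support in $[-r^{\eta-1},r^{\eta-1}]$.
Apply \eqref{eq:SF} at scale $r^{1-\eta}$. This is uniform in $\sigma$, since the surfaces are dilates of one hyperboloid.
Each slab contains $O(r^{C\eta})$ values of $\theta$, and the cutoffs make the times outside $[t_0-r/2,t_0+3r/2]$ negligible.
Up to negligible errors, we obtain
\begin{equation*}
\int_{\R^m\times I}|\tilde u_\sigma|^{p_c}\lesssim r^{C\eta}\int g_\sigma^{1+1/m}.
\end{equation*}
By \eqref{eq:aT}, $g_\sigma\lesssim rg$ and $\int g_\sigma\rmd\sigma\lesssim g$.
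Hence \eqref{eq:bernstein} and H\"older's inequality bound the integral in the lemma by $r^{1/m+C\eta}\int g^{1+1/m}$.
After the change of variables \eqref{eq:proj} and a horizontal dilation by $1/N$, \eqref{eq:KM} gives
\begin{equation*}
\int g^{1+1/m}\lesssim r^{C\eta}(AN^{-m}c_0^2)^{1/m}\,r\|c\|^2=r^{1/m+C\eta}\|c\|^2,
\end{equation*}
where we used \eqref{eq:A}.
\end{proof}

\section{A Two-Ends Furstenberg Inequality}\label{sec:twoends}
In this section a line is an affine map $\ell(t)=\ell(0)+tv_\ell$ from $[0,1]$ to $\R^m$.
Let $\cL$ be a finite family of lines, with repetitions allowed, and let each line have a measurable shading $S(\ell)\subset[0,1]$.
We give $[0,1]\times\Z^m$ the product of Lebesgue measure and counting measure. For $A,B\geq1$, consider two conditions.
\begin{itemize}
\item[(H1)] Every unit ball contains $v_\ell$ for at most $A$ lines.
\item[(H2)] For every $(t,k)\in[0,1]\times\Z^m$ and every ball of radius $\rho\geq1$, at most $B\rho^{m/2}$ lines have $t\in S(\ell)$, $[\ell(t)]=k$, and $v_\ell$ in the ball.
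\end{itemize}

\begin{theorem}\label{thm:twoends}
Let $\varepsilon>0$, let $\varepsilon_1>0$ be sufficiently small in terms of $\varepsilon$ and $m$, and let $\varepsilon_2>0$.
Suppose that $\cL$ satisfies {\rm(H1)} and that its slopes lie in a ball of radius $3N$.
Suppose that $|S(\ell)|=\lambda\geq1/N$ for all $\ell$, and that
\begin{equation*}
|S(\ell)\cap J|\leq N^{-\varepsilon_2}\lambda\quad\text{for every interval $J$ of length }N^{-\varepsilon_1}.
\end{equation*}
Let $E=\{(t,[\ell(t)]):\ell\in\cL,\ t\in S(\ell)\}$ and $\mu=\lambda\#\cL/|E|$. Then
\begin{equation}\label{eq:bush}
\mu\lesssim AN^{\varepsilon}N^{m/2}.
\end{equation}
If $m\geq30$, then also
\begin{equation}\label{eq:new}
\mu\lesssim AN^\varepsilon\big(N^{\alpha-1}\lambda^{-1/2}\big)^{m/\alpha}.
\end{equation}
\end{theorem}

Inequality \eqref{eq:bush} is Bourgain's bush estimate \cite{B91}.
To leading order in $m$, the two-ends inequality from \cite{KT} that is used in \cite{WW,ST} is \eqref{eq:new} with $7/4$ in place of $\alpha$.

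\subsection{Random Flags}
A \emph{random flag} is a random pair $(\ell,t)$ with $\ell\in\cL$ and $t\in S(\ell)$, such that $t$ has a conditional density $f_\ell$ given $\ell$, and
\begin{equation*}
\Delta:=-\mathsf h(t|\ell)=\E\log f_\ell(t)<\infty .
\end{equation*}
Its point is $X=(t,[\ell(t)])$, and $t$ is the height of $X$. Put
\begin{equation*}
h=H(\ell),\qquad g=H(\ell|X),\qquad\pi=I(\ell;X)=h-g,\qquad\iota=I(\ell;t).
\end{equation*}
Since $\mathsf h(t)\leq0$, we have $0\leq\iota\leq\Delta$. The concentration of the heights is measured by
\begin{equation*}
\cE=1+\sup_{\ell,\ t'\in[0,1]}\int\log\frac1{|t-t'|}\,f_\ell(t)\rmd t .
\end{equation*}
Write $a=\log A$, $b=\log B$ and $G_\beta=(2-\beta)a+(\beta-1)b$. For $5/3<\beta\leq2$, we consider the assertions
\begin{align*}
\mathsf E(\beta):&\qquad\beta g\leq(\beta-1)h+G_\beta+\frac m2\Delta+C_\beta\cE,\\
\mathsf K(\beta):&\qquad\beta g\leq(\beta-1)h+G_\beta+\frac{2m}3\Delta+C_\beta .
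\end{align*}
Each is to hold for all $A,B$, all families satisfying (H1) and (H2), and all random flags, with $C_\beta$ depending only on $\beta$ and $m$.

Conditions (H1) and (H2) give
\begin{equation}\label{eq:ab}
H(\ell\,|\,[v_\ell])\leq a+O(1),\qquad H(\ell\,|\,X,[v_\ell])\leq b+O(1).
\end{equation}
Let $X,X'$ be conditionally independent copies of the point given $\ell$.
They determine $v_\ell$ up to an error $O(1/|t-t'|)$. By Lemma \ref{lem:entropy}(1) and \eqref{eq:ab},
\begin{equation}\label{eq:twopoints}
H(\ell|X,X')\leq b+O(\cE).
\end{equation}
The left side is at least $h-2\pi=2g-h$ by Lemma \ref{lem:entropy}(4). This proves $\mathsf E(2)$.

The following lemma is an entropy version of Wolff's two-ends reduction \cite{W95}.
The exponent $m/2$ in (H2) is what keeps the coefficient of $\Delta$ as small as $2m/3$.

\begin{lemma}\label{lem:localize}
If $5/3<\beta\leq2$, then $\mathsf E(\beta)$ implies $\mathsf K(\beta)$.
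\end{lemma}

\begin{proof}
We may assume that the densities are bounded. Indeed, condition on $f_\ell(t)\leq K$ and let $K\to\infty$.
As $\cL$ is finite, $h$, $g$ and $\Delta$ converge by dominated convergence.

Fix a small $\eta>0$. For each $\ell$, choose dyadic intervals $J_1,J_2,\ldots$ successively, for as long as some mass remains.
Given $J_1,\ldots,J_{k-1}$, restrict $f_\ell$ to the complement of their union, and let $W_k$ be the remaining mass.
Let $J_k$ maximize the remaining mass of $J$ divided by $|J|^\eta$, and let $w_k$ be the remaining mass of $J_k$.
A maximizer exists because $f_\ell$ is bounded, and
\begin{equation*}
|J_k|^\eta W_k\leq w_k\leq\|f_\ell\|_\infty|J_k|.
\end{equation*}
Thus $W_k\leq\|f_\ell\|_\infty^\eta w_k^{1-\eta}\to0$.

Let $J$ be the first $J_k$ that contains $t$, and put $Y=\E\log(1/|J|)$.
We have $\sum_kw_k\log(1/W_k)\leq\int_0^1\log(1/s)\rmd s=1$.
The last display now shows that $Y<\infty$ and $H(J|\ell)\leq\eta Y+1$.

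Condition on $J$ and rescale $J$ to $[0,1]$. The slopes are multiplied by $|J|$, so (H1) and (H2) hold with $O(A|J|^{-m})$ and $B|J|^{-m/2}$.
By maximality, each new density gives mass at most $|J'|^\eta$ to each dyadic interval $J'$. Hence $\cE=O_\eta(1)$.
The average of the new values of $\Delta$ is
\begin{equation*}
\overline\Delta=\Delta+H(J|\ell)-Y,\qquad 0\leq\overline\Delta\leq\Delta-(1-\eta)Y+1 .
\end{equation*}
Averaging $\mathsf E(\beta)$ over $J$, we get
\begin{equation*}
\beta H(\ell|X,J)\leq(\beta-1)h+G_\beta+\frac{m(3-\beta)}2Y+\frac{2m}3\overline\Delta+O_{\beta,\eta}(1).
\end{equation*}
The interval $J$ is determined by $t$ and $|J|$.
Gibbs' inequality with geometric weights gives $H(|J|)\leq\eta Y+O_\eta(1)$, so $H(\ell|X,J)\geq g-\eta Y-O_\eta(1)$.
We arrive at $\mathsf K(\beta)$ with the additional term
\begin{equation*}
\Big(\frac{m(3-\beta)}2+\beta\eta-\frac{2m}3(1-\eta)\Big)Y .
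\end{equation*}
Since $\beta>5/3$, this term is nonpositive for small $\eta$.
\end{proof}

\subsection{The Iteration}

\begin{lemma}\label{lem:iterate}
Let $m\geq30$ and $\alpha<\beta\leq2$. Then $\mathsf K(\beta)$ implies $\mathsf E(\beta')$, where
\begin{equation*}
\beta'=\frac{3\beta^2+2\beta-2}{\beta^2+3\beta-2}.
\end{equation*}
\end{lemma}

\begin{proof}
Assume $\cE<\infty$. In this proof, $\preceq$ denotes inequality up to an additive error $O_\beta(\cE)$.

\medskip\noindent\textit{(a) A chain of three lines.}
Form a Markov chain
\begin{equation*}
\ell_0,\ X_0,\ \ell_1,\ X_1,\ \ell_2,\ X_2
\end{equation*}
in which each line and an adjacent point have the joint law of $(\ell,X)$.
Attach to each $\ell_j$ a further point $Y_j$ with the same joint law, conditionally independent of everything else given $\ell_j$.
Let $t_j$ and $\tau_j$ be the heights of $X_j$ and $Y_j$, and let $v$ be the slope of $\ell_0$. Define
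\begin{equation*}
s_0=\tau_0-t_0,\qquad\chi_j=\frac{\tau_j-t_j}{\tau_j-t_{j-1}},\qquad s_j=\chi_js_{j-1}\quad(j=1,2),
\end{equation*}
and, for $j=0,1,2$,
\begin{equation*}
\nu_j=\ell_j(t_j)+s_jv,\qquad V_j=(t_0,\ldots,t_j,s_j,[\nu_j]),\qquad\mathbf L_j=(\ell_0,\ldots,\ell_j).
\end{equation*}
Two heights on one line are conditionally independent given that line.
Therefore $\E|\log|\chi_j||$ and $\E|\log|s_j||$ are $O(\cE)$.

Since $\nu_0=\ell_0(\tau_0)$, the variable $V_0$ is equivalent to $(t_0,Y_0)$.
For $j=1,2$, we have $t_j=\chi_jt_{j-1}+(1-\chi_j)\tau_j$ and $\ell_j(t_{j-1})=\ell_{j-1}(t_{j-1})+O(1)$. Consequently
\begin{equation*}
\nu_j=\chi_j\nu_{j-1}+(1-\chi_j)\ell_j(\tau_j)+O(|\chi_j|).
\end{equation*}
Given the heights, $s_j$ and $s_{j-1}$ determine each other. Parts (1) and (3) of Lemma \ref{lem:entropy} now yield
\begin{equation}\label{eq:swap}
H(\mathbf L_j|V_{j-1},t_j,Y_j)\preceq H(\mathbf L_j|V_j,Y_j).
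\end{equation}

\medskip\noindent\textit{(b) The conditional flags.}
Let $\Omega=(\mathbf L_2,t_0,t_1,t_2)$ and $e_j=-\mathsf h(s_j|\Omega)$.
Given $\Omega$, the $\tau_j$ are independent with densities $f_{\ell_j}$. Thus $e_0=\Delta$.
Conditioning further on $\tau_j$ gives $e_j\preceq e_{j-1}$, and Lemma \ref{lem:entropy}(2) gives $0\preceq e_j$. In particular all $e_j$ are finite.

The change of variables $(\tau_j,s_{j-1})\mapsto(\tau_j,s_j)$ has Jacobian $\chi_j$, so
\begin{equation*}
\mathsf h(\tau_j|\Omega,s_j)=-\Delta-e_{j-1}+\E\log|\chi_j|+e_j .
\end{equation*}
Since $(\ell_j,V_j)$ is a function of $(\Omega,s_j)$, the quantity $\Delta_j=-\mathsf h(\tau_j|\ell_j,V_j)$ satisfies $\Delta_j\preceq\Delta+e_{j-1}-e_j$. Hence
\begin{equation}\label{eq:deficit}
\beta\Delta_1+(\beta-1)\Delta_2\preceq(3\beta-1)\Delta-e_1-(\beta-1)e_2\preceq(3\beta-1)\Delta .
\end{equation}

For $j=1,2$, the pair $(\ell_j,\tau_j)$ conditioned on almost any value of $V_j$ is therefore a random flag, with point $Y_j$.
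Apply $\mathsf K(\beta)$ to it and average. Then add the inequality
$\beta H(\mathbf L_{j-1}|\ell_j,V_j,Y_j)\leq\beta H(\mathbf L_{j-1}|\ell_j,V_j)$.
With $M_j=H(\mathbf L_j|V_j)$, this gives
\begin{equation}\label{eq:fibre}
\beta H(\mathbf L_j|V_j,Y_j)\preceq(\beta-1)M_j+H(\mathbf L_{j-1}|\ell_j,V_j)+G_\beta+\frac{2m}3\Delta_j .
\end{equation}

\medskip\noindent\textit{(c) The terms of \eqref{eq:fibre}.}
The pair $(X_j,V_j)$ determines $v$ up to an error $O(1/|s_j|)$, and $(\ell_j,V_j)$ determines $X_{j-1}$ and $X_j$.
Also $(\ell_0,t_0)$ determines $X_0$. By \eqref{eq:ab} and \eqref{eq:twopoints},
\begin{equation}\label{eq:back}
H(\ell_0|\ell_1,V_1)\preceq b,\qquad H(\ell_0|X_2,V_2)\preceq a,\qquad H(\mathbf L_1|\ell_2,V_2)\preceq a+b .
\end{equation}
The paths $(Y_0,\ell_0,X_0,\ell_1,Y_1)$ and $(X_0,\ell_1,X_1,\ell_2,X_2)$ have the same law, so we may define
\begin{equation*}
w=H(\ell_0,\ell_1|Y_0,t_0,Y_1)=H(\ell_1,\ell_2|X_0,t_1,X_2).
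\end{equation*}
The Markov property gives $H(\mathbf L_1|t_0)=h-\iota+g$ and $H(\mathbf L_2|V_1)=M_1+g$.
By Lemma \ref{lem:entropy}(4),
\begin{gather}
w\geq h-\iota+g-2\pi=2g-\pi-\iota,\label{eq:w}\\
H(\mathbf L_1|V_0,t_1,Y_1)\geq w-\iota,\qquad H(\mathbf L_2|V_1,t_2,Y_2)\geq M_1+g-\pi-\iota .\label{eq:lower}
\end{gather}
To bound $M_2$, reveal first $[\ell_2(t_2)]$, then $\ell_0$, and then $(\ell_1,\ell_2)$.
Since $H([\ell(t)]\,|t)=\pi-\iota$, \eqref{eq:back} gives
\begin{equation}\label{eq:M2}
M_2\preceq\pi-\iota+a+w .
\end{equation}

\medskip\noindent\textit{(d) Conclusion.}
Insert \eqref{eq:swap}, \eqref{eq:back}, \eqref{eq:lower} and \eqref{eq:M2} in \eqref{eq:fibre}. We obtain
\begin{align*}
\beta(w-\iota)&\preceq(\beta-1)M_1+b+G_\beta+\tfrac{2m}3\Delta_1,\\
\beta(M_1+g-\pi-\iota)&\preceq(\beta-1)(\pi-\iota+w)+\beta a+b+G_\beta+\tfrac{2m}3\Delta_2 .
\end{align*}
Add $\beta$ times the first line to $\beta-1$ times the second.
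The terms in $M_1$ cancel, and $(2\beta-1)w$ remains on the left.
Put $Q=\beta^2+3\beta-2$. By \eqref{eq:w} and \eqref{eq:deficit},
\begin{equation*}
Qg\preceq\beta(2\beta-1)(\pi+b)+(4\beta-\beta^2-2)a+Q\iota+\frac{2m}3(3\beta-1)\Delta .
\end{equation*}
Here $\beta(2\beta-1)=(\beta'-1)Q$ and $4\beta-\beta^2-2=(2-\beta')Q$.
Moreover $3\beta-1\leq7Q/10$, because $7\beta^2-9\beta-4>0$ for $\beta\geq5/3$.
Using $\pi=h-g$ and $\iota\leq\Delta$, we find
\begin{equation*}
\beta'g\preceq(\beta'-1)h+G_{\beta'}+\Big(1+\frac{7m}{15}\Big)\Delta .
\end{equation*}
For $m\geq30$ the last coefficient is at most $m/2$.
\end{proof}

The map $\beta\mapsto\beta'$ has derivative $(7\beta^2-8\beta+2)/Q^2>0$ on $[\alpha,2]$, and $\beta-\beta'=(\beta^3-4\beta+2)/Q$.
Its iterates starting at $2$ therefore decrease to $\alpha>5/3$.
By Lemmas \ref{lem:localize} and \ref{lem:iterate}, if $m\geq30$ then $\mathsf E(\beta)$ holds for values of $\beta$ arbitrarily close to $\alpha$.

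\subsection{Proof of Theorem \ref{thm:twoends}}
We may assume that $N$ is large, since $\mu\leq\#\cL\lesssim AN^m$.
Let $\cL'$ consist of the lines with slope in a given cube of side $\rho\geq1$, so that $\#\cL'\lesssim A\rho^m$.
For $F\subset E$, let $\lambda_\ell$ be the measure of $\{t\in S(\ell):(t,[\ell(t)])\in F\}$.
Write $\sum_{\ell\in\cL'}\lambda_\ell=\phi\lambda\#\cL'$.

Count the triples $(\ell,t,t')$ in which $\ell\in\cL'$, both heights belong to this set, and $|t-t'|\geq N^{-\varepsilon_1}/2$.
By (H1), two points with such heights lie on $O(AN^{m\varepsilon_1})$ lines. If $\phi\geq2N^{-\varepsilon_2}$, it follows that
\begin{equation*}
\tfrac12\phi^2\lambda^2\#\cL'\leq\sum_{\ell\in\cL'}\lambda_\ell(\lambda_\ell-N^{-\varepsilon_2}\lambda)\lesssim AN^{m\varepsilon_1}|F|^2 .
\end{equation*}
In that case the average multiplicity of $\cL'$ on $F$ satisfies
\begin{equation}\label{eq:localbush}
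\frac{\phi\lambda\#\cL'}{|F|}\leq C_0AN^{m\varepsilon_1/2}\rho^{m/2}.
\end{equation}
Taking $\cL'=\cL$ and $F=E$ proves \eqref{eq:bush}.

Now let $F$ be the set where the multiplicity of $\cL'$ exceeds the right side of \eqref{eq:localbush}.
Then we must have $\phi<2N^{-\varepsilon_2}$. Delete the corresponding parts of the shadings of $\cL'$.
Do this for every dyadic cube of side $1\leq\rho\leq8N$, always computing multiplicities with the original shadings.
A proportion $O(N^{-\varepsilon_2}\log N)$ of the total measure is deleted.
So at least half of the lines keep at least half of their shading, and we discard the others.
The remaining family satisfies (H2) with $B=O(AN^{m\varepsilon_1/2})$.

Choose $\ell$ uniformly from this family, and $t$ uniformly from its remaining shading. Then
\begin{equation*}
\Delta\leq\log(2/\lambda),\qquad\log(\#\cL/2)\leq h\leq a+m\log N+O(1).
\end{equation*}
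The densities are at most $2N$ and give mass at most $2N^{-\varepsilon_2}$ to intervals of length $N^{-\varepsilon_1}$.
Splitting the integral in $\cE$ at the distances $N^{-\varepsilon_1}/2$ and $N^{-2}$ gives $\cE\lesssim1+\varepsilon_1\log N$.

The entropy of $X$ with respect to the measure on $[0,1]\times\Z^m$ equals $\pi-\Delta$, and it is at most $\log|E|$.
Hence $g=h-\pi\geq\log\mu-O(1)$. Now $\mathsf E(\beta)$ gives
\begin{equation*}
\beta\log\mu\leq\beta a+(\beta-1)m\log N+\frac m2\log\frac1\lambda+O_\beta(1+\varepsilon_1\log N).
\end{equation*}
Take $\beta$ close to $\alpha$ in terms of $\varepsilon$, and then take $\varepsilon_1$ small. This proves \eqref{eq:new}.\qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:conditional}}\label{sec:proof}
Let $p_0=p_n$ in the case of Theorem \ref{thm:main}, and $p_0=p_c+8/m^2$ in the case of Theorem \ref{thm:conditional}.
In both cases $p_c\leq p_0\leq p_*$.

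\begin{theorem}\label{thm:local}
Under the hypotheses of the corresponding theorem, for every $\varepsilon>0$, $D\geq2$ and $c\in\ell^2$,
\begin{equation}\label{eq:local}
\int_{\R^n\times I}\Big|\sum_Pc_Pu_P\Big|^{p_0}\lesssim r^\varepsilon\|c\|^2\cM(c)^{p_0/2-1},
\end{equation}
uniformly in $R$ and $I$.
\end{theorem}

\begin{proof}
\noindent\textbf{Step 1. Reduction to normalized sums.}
By truncation and homogeneity, assume that $c$ is finitely supported and $\cM(c)=1$. Then $|c_P|\leq1$.
Group the labels according to the cube $q$, from a grid of cubes of diameter $r/2$, that contains $x_P(t_0)$. Let $u_q$ be the corresponding sums.

The enlargements of the cubes by distance $2r$ have bounded overlap.
Outside the enlargement of its own cube, a packet has $d_P\geq r$ at all times in $I$. So \eqref{eq:decay} and Schur's test give
\begin{equation*}
\int_{\R^n\times I}\Big|\sum_qu_q\Big|^{p_0}\lesssim\sum_q\int_{\R^n\times I}|u_q|^{p_0}+\|c\|^2 .
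\end{equation*}
Each $u_q$ has $O(r^C)$ terms. In particular, \eqref{eq:local} holds with $r^C$ in place of $r^\varepsilon$.

Let $\kappa_*$ be the infimum of the $\kappa\geq0$ such that \eqref{eq:local} holds with $r^\kappa$ for every $D$.
Suppose, for a contradiction, that $\kappa_*>0$. Choose $\varepsilon\ll\kappa_*$.
Choose $\varepsilon_1\leq\varepsilon$ so small that Theorem \ref{thm:twoends} applies with $\varepsilon$ and $2\varepsilon_1$.
Put $\varepsilon_2=\varepsilon_1\kappa_*/4$, and take $\eta\ll\min\{\varepsilon_1,\varepsilon_2\}$. None of these choices depends on $D$.

In each $u_q$, the coefficients below $r^{-K}$ times the largest one make an acceptable contribution if $K$ is large.
The others form $O(\log r)$ normalized sums.
It is therefore enough to prove, for a normalized sum $u$ and large $r$, that
\begin{equation}\label{eq:goal}
\int_{\R^n\times I}|u|^{p_0}\lesssim r^{\kappa_*-2\varepsilon_2}\|c\|^2 .
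\end{equation}
Discard the cells on which the $L^{p_0}$ norm of $u$ is below $r^{-K}c_0$, and sort the rest dyadically by this norm.
If no cell is left, \eqref{eq:goal} holds.
Otherwise we obtain a set $X$ of cells on which these norms are comparable, with
\begin{equation}\label{eq:X}
\int_{\R^n\times I}|u|^{p_0}\lesssim(\log r)\int_X|u|^{p_0}+\|c\|^2 .
\end{equation}

\medskip\noindent\textbf{Step 2. Two-ends reduction.}
Divide $I$ into intervals $I'$ of length $r'$, the largest power of $4$ not exceeding $r^{1-\varepsilon_1}$.
Each cell lies over one $I'$. Let $k(P,I')$ be the number of cells $B\in X$ over $I'$ with $P\sim B$.
For dyadic $k,k'\geq1$, say that $(P,I')$ has type $(k,k')$ if
\begin{equation*}
k\leq k(P,I')<2k,\qquad k'\leq\#\{I'':k\leq k(P,I'')<2k\}<2k' .
\end{equation*}
There are $O(\log^2r)$ types.
On each cell of $X$, up to a negligible error, $u$ is the sum of the contributions of the types.

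By the pigeonhole principle, there are a type $(k,k')$ and a subset $X_1\subset X$, with $\#X_1\gtrsim\#X/\log^2r$, that have the following property.
Let $u_{I'}$ be the subsum over the $P$ for which $(P,I')$ has this type. Then
\begin{equation}\label{eq:X1}
\int_B|u|^{p_0}\lesssim(\log r)^C\int_B|u_{I'}|^{p_0}\quad\text{for every }B\in X_1\text{ over }I'.
\end{equation}
Since the norms of $u$ are comparable on $X$, \eqref{eq:X} and \eqref{eq:X1} give
\begin{equation}\label{eq:X2}
\int_{\R^n\times I}|u|^{p_0}\lesssim r^\eta\sum_{I'}\int_{X_2(I')}|u_{I'}|^{p_0}+\|c\|^2
\end{equation}
for every $X_2\subset X_1$ with $\#X_2\geq\#X_1/2$. Here $X_2(I')$ denotes the cells of $X_2$ over $I'$.

\medskip\noindent\textbf{Step 3. The concentrated case.}
Suppose that $k'<r^{\varepsilon_2}$. Each label occurs in fewer than $2k'$ of the sums $u_{I'}$.
Expand $u_{I'}$ by Lemma \ref{lem:descent}, and apply \eqref{eq:local} at scale $r'$ with the exponent $\kappa_*+\eta$ and the parameter $2D$. We get
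\begin{equation*}
\sum_{I'}\int_{\R^n\times I'}|u_{I'}|^{p_0}\lesssim r^{(1-\varepsilon_1)\kappa_*+C\eta}k'\|c\|^2\leq r^{\kappa_*-3\varepsilon_2+C\eta}\|c\|^2 .
\end{equation*}
With \eqref{eq:X2}, this proves \eqref{eq:goal}.

\medskip\noindent\textbf{Step 4. Geometric estimate.}
Now suppose that $k'\geq r^{\varepsilon_2}$. Let $\cW_1$ be the set of labels that occur in some $u_{I'}$.
Call $(P,B)$ an incidence if $B\in X$, $P\sim B$, and $P$ occurs in $u_{I'}$ for the interval $I'$ under $B$.
Each $P\in\cW_1$ has between $kk'$ and $4kk'$ incidences.

Consider the lines $\ell_P$ of Section \ref{sec:projected}. They satisfy (H1) with $A$ as in \eqref{eq:A}.
Only $O(r^{m\eta})$ cells with the same time interval meet $\Pi_P$.
Hence the image under \eqref{eq:proj} of the times of the cells incident to $P$ contains a set $S(\ell_P)$ of measure
\begin{equation*}
\lambda=c_1r^{-m\eta}kk'/N,
\end{equation*}
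where $c_1>0$ is a small constant. We have $1/N\leq\lambda\leq1$.

An interval of length $r^{-\varepsilon_1}=N^{-2\varepsilon_1}$ in $s$ corresponds to $O(1)$ of the intervals $I'$.
It therefore meets $S(\ell_P)$ in measure
\begin{equation*}
O(k/N)=O(r^{m\eta}\lambda/k')\leq N^{-\varepsilon_2}\lambda .
\end{equation*}
So Theorem \ref{thm:twoends} applies. Each cell contributes measure $O(r^{m\eta}/N)$ to the set $E$, whence $|E|\lesssim r^{m\eta}\#X/N$.

Write $\lambda=N^{-\varsigma}$, where $0\leq\varsigma\leq1$. For Theorem \ref{thm:conditional} put $\gamma=m/2$. For Theorem \ref{thm:main} put
\begin{equation}\label{eq:gamma}
\gamma=\min\Big\{\frac m2,\ m-\frac{m(2-\varsigma)}{2\alpha}\Big\}.
\end{equation}
By Theorem \ref{thm:twoends}, the number of incidences is at most
\begin{equation*}
4kk'\#\cW_1\lesssim r^{m\eta}N\lambda\#\cW_1\lesssim r^{C\varepsilon}AN^\gamma\#X .
\end{equation*}
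By Markov's inequality, at least half of the cells of $X_1$ have $O(r^{C\varepsilon}AN^\gamma)$ incidences each. Let $X_2$ be the set of these cells.

\medskip\noindent\textbf{Step 5. The two-ends case.}
Fix $I'$. Lemma \ref{lem:dec} and \eqref{eq:A} give
\begin{equation}\label{eq:high}
\int_{X_2(I')}|u_{I'}|^{p_*}\lesssim r^{C\varepsilon}N^{2(2-m+\gamma)/m}\|c\|^2 .
\end{equation}
On a cell $B$, keep only the labels incident to $B$, and apply \eqref{eq:bessel} at each time of the cell.
These times form an interval of length $N$, and each label is incident to fewer than $2k$ cells over $I'$. Therefore
\begin{equation}\label{eq:low}
\int_{X_2(I')}|u_{I'}|^2\lesssim Nk\|c\|^2\lesssim r^{C\varepsilon}N^{2-\varsigma}\|c\|^2 .
\end{equation}

For Theorem \ref{thm:main}, we interpolate \eqref{eq:high} with \eqref{eq:low}.
For Theorem \ref{thm:conditional}, we interpolate \eqref{eq:high} with Lemma \ref{lem:critical}.
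As computed in Appendix \ref{sec:exponents}, in both cases H\"older's inequality gives
\begin{equation}\label{eq:final}
\int_{X_2(I')}|u_{I'}|^{p_0}\lesssim r^{C\varepsilon}\|c\|^2 .
\end{equation}
There are $O(r^{\varepsilon_1})$ intervals $I'$, and $\varepsilon\ll\kappa_*$. So \eqref{eq:X2} again implies \eqref{eq:goal}.
This contradicts the definition of $\kappa_*$, and hence $\kappa_*=0$.
\end{proof}

To finish, let $\supp\widehat f\subset\Gamma_2$ and let $R$ be dyadic.
Divide $[R,2R]$ into one or two intervals $I$ whose length is a power of $4$.
On each of them, $U(t)f=\sum c_Pu_P$ with $D=2$ and $c_P=\langle U(t_0)f,\psi_P\rangle$.
By \eqref{eq:bessel} and Lemma \ref{lem:initial}, $\|c\|\leq\|f\|_2$ and $\cM(c)\lesssim R^{m+\varepsilon}\|f\|_\infty^2$.
Thus Theorem \ref{thm:local} gives \eqref{eq:mixed}.
Theorems \ref{thm:main} and \ref{thm:conditional} and Corollary \ref{cor:cone} now follow from Section \ref{sec:red}.

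\appendix
\section{Computation of the exponents}\label{sec:exponents}
We verify \eqref{eq:final}. For Theorem \ref{thm:main}, write $p_0=2+4/q$ with $q=m+(m-4)/\alpha$.
Then $p_0=\vartheta p_*+2(1-\vartheta)$ with $\vartheta=m/q$.
The power of $N$ produced by \eqref{eq:high} and \eqref{eq:low} is
\begin{equation*}
\frac2q(2-m+\gamma)+\Big(1-\frac mq\Big)(2-\varsigma).
\end{equation*}
It is nonpositive exactly when
\begin{equation}\label{eq:constraint}
(m-4)\frac{2-\varsigma}\alpha\leq2m-4-2\gamma .
\end{equation}
Put $x=(2-\varsigma)/\alpha$. By \eqref{eq:gamma}, the right side of \eqref{eq:constraint} equals $m\max\{1,x\}-4$.
This is at least $(m-4)x$, both for $x\leq1$ and for $x\geq1$.

For Theorem \ref{thm:conditional}, we have $\gamma=m/2$, so the power of $r$ in \eqref{eq:high} is $2/m-1/2$.
In Lemma \ref{lem:critical} it is $2/m$.
With $\vartheta=4/m\leq1$, we have $p_0=\vartheta p_*+(1-\vartheta)p_c$, and the resulting power of $r$ is $2/m-\vartheta/2=0$.

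\begin{thebibliography}{99}

\bibitem{B91} J. Bourgain, Besicovitch type maximal operators and applications to Fourier analysis, \emph{Geom. Funct. Anal.} 1 (1991), 147--187.

\bibitem{B99} J. Bourgain, On the dimension of Kakeya sets and related maximal inequalities, \emph{Geom. Funct. Anal.} 9 (1999), 256--282.

\bibitem{BD} J. Bourgain and C. Demeter, The proof of the $\ell^2$ decoupling conjecture, \emph{Ann. of Math.} 182 (2015), 351--389.

\bibitem{Ca} A. Carbery, A remark on reverse Littlewood--Paley, restriction and Kakeya, arXiv:1507.02515.

\bibitem{GHLW} S. Gan, D. He, X. Li and S. Wu, On local smoothing estimates for wave equations, arXiv:2502.05973.

\bibitem{GWX} C. Gao, S. Wu and Y. Xi, Sharp microlocal Kakeya--Nikodym estimates for eigenfunctions with applications, arXiv:2509.01116.

\bibitem{GR} B. Green and I. Ruzsa, On the arithmetic Kakeya conjecture of Katz and Tao, arXiv:1712.02108.

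\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, On Falconer's distance set problem in the plane, \emph{Invent. Math.} 219 (2020), 779--830.

\bibitem{GWZ} L. Guth, H. Wang and R. Zhang, A sharp square function estimate for the cone in $\R^3$, \emph{Ann. of Math.} 192 (2020), 551--581.

\bibitem{HNS} Y. Heo, F. Nazarov and A. Seeger, Radial Fourier multipliers in high dimensions, \emph{Acta Math.} 206 (2011), 55--92.

\bibitem{HZ} J. Hickman and J. Zahl, A note on Fourier restriction and nested polynomial Wolff axioms, arXiv:2010.02251.

\bibitem{KT} N. H. Katz and T. Tao, New bounds for Kakeya problems, \emph{J. Anal. Math.} 87 (2002), 231--263.

\bibitem{LW} I. {\L}aba and T. Wolff, A local smoothing estimate in higher dimensions, \emph{J. Anal. Math.} 88 (2002), 149--171.

\bibitem{MS} W. P. Minicozzi II and C. D. Sogge, Negative results for Nikodym maximal functions and related oscillatory integrals in curved space, \emph{Math. Res. Lett.} 4 (1997), 221--237.

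\bibitem{O} OpenAI, Bochner--Riesz multipliers in three dimensions, preprint, 2026, github.com/openai/math.

\bibitem{Sm} H. F. Smith, A Hardy space for Fourier integral operators, \emph{J. Geom. Anal.} 8 (1998), 629--653.

\bibitem{So} C. D. Sogge, Propagation of singularities and maximal functions in the plane, \emph{Invent. Math.} 104 (1991), 349--376.

\bibitem{ST} W. Sun and J. Tan, Local smoothing estimates of a class of Schr\"odinger operators on waveguides using refined decoupling, arXiv:2610.41219.

\bibitem{T99} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture, \emph{Duke Math. J.} 96 (1999), 363--375.

\bibitem{T25} T. Tao, Sum-difference exponents for boundedly many slopes, and rational complexity, arXiv:2511.15135.

\bibitem{WW} H. Wang and S. Wu, Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities, arXiv:2411.08871.

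\bibitem{XW} X. Wang, Restriction estimates using multilinear Kakeya, arXiv:2610.17752.

\bibitem{W95} T. Wolff, An improved bound for Kakeya type maximal functions, \emph{Rev. Mat. Iberoam.} 11 (1995), 651--674.

\bibitem{W00} T. Wolff, Local smoothing type estimates on $L^p$ for large $p$, \emph{Geom. Funct. Anal.} 10 (2000), 1237--1288.

\end{thebibliography}

\end{document}
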